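\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\Ex{\mathbb{E}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\dist{\operatorname{dist}}
\newcommand\tr{\operatorname{tr}}
\newcommand\X{\mathcal{X}}
\newcommand\K{\mathcal{K}}
\newcommand\ep{\epsilon}
\newcommand\ut{\tilde u}
\newcommand\wt{\tilde w}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Density of states of the quantum Lorentz gas]
{Smoothness and low density asymptotics of the density of states
of the quantum Lorentz gas}
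\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=-\Delta+\sum_{y\in\omega}u(x-y)$ on $\R^d$, where $\omega$ is a Poisson
process of density $\rho$ and $u$ is a real symbol of order less than $-d$.
Klopp showed that Lifshitz's expansion of the density of states in powers of
$\rho$ is asymptotic in the sense of distributions. Its coefficients are
many-body spectral shift functions. We prove that the expansion of the
integrated density of states holds to all orders at each positive energy. For
repulsive $u$, of any strength, we prove that the density of states is
$C^\infty$ above an energy which is of order $\rho$ at low density. For a class
of dilation analytic repulsive potentials it is analytic there, and Lifshitz's
series converges.
\end{abstract}
\maketitle

\section{Introduction}
Let $H=-\Delta+\sum_{y\in\omega}u(x-y)$ be the Hamiltonian of the quantum
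Lorentz gas on $\R^d$, $d\geq1$. Here $\omega$ is a Poisson process of density
$\rho$, and $u$ is real with
$|\partial^ju|\leq C_j\langle x\rangle^{-\alpha-|j|}$ for all multi-indices $j$
and some $\alpha>d$. Let $N(\rho,E)$ be the integrated density of states.
Lifshitz \cite{Li} proposed to compute it as a power series in $\rho$, whose
$k$th term comes from clusters of $k$ scatterers. To describe that term, put
\begin{align}
T_k(\phi;y)&=\sum_{S\subset\{1,\dots,k\}}(-1)^{k-|S|}
\phi\Big(-\Delta+\sum_{j\in S}u(\cdot-y_j)\Big),\notag\\
\sigma_k(\phi)&=\lim_{\Lambda\uparrow\R^d}\int_{\Lambda^k}T_k(\phi;y)(0,0)\,dy,
\qquad\phi\in C_c^\infty(\R).\label{eq:sigma}
\end{align}
The operator $T_k$ is the cluster combination of Vasy and Wang \cite{VW}, for
one light particle and $k$ infinitely heavy ones. By translation covariance,
$\sigma_k$ can be viewed as their spectral shift function integrated over the
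relative positions of the heavy particles. Klopp \cite{Kl} proved, for rapidly
decaying $u$, that $dN$ has a full asymptotic expansion in $\rho$ as a
distribution in $E$.

Smearing in $E$ amounts to following the particle for a bounded time, during
which it meets few scatterers. At a sharp energy there is no such cutoff. To our
knowledge it has remained open, for $d\geq2$, whether the expansion holds at a
fixed positive energy, whether $dN$ has a smooth density there, and whether the
series converges. We answer the first question for all $u$, and the other two
under repulsivity assumptions.

Call $u$ \emph{repulsive} if $u\geq0$, $u\not\equiv0$, and for some
$\gamma,r_0>0$ and $q\in[2,\infty]$,
\begin{equation}\label{eq:rep}
-x\cdot\nabla u\geq\gamma\min(1,|x|/r_0)^q\,u.
\end{equation}
For $q=\infty$ the power means the indicator of $|x|\geq r_0$. We set
$\kappa(E)=\min(E,E^{2/(q+2)})$.

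\begin{thm*}(See Theorems~\ref{thm:smooth} and \ref{thm:asymp}.)
\begin{enumerate}
\item For every $u$ there are $N_k\in C^\infty((0,\infty))$, with
$k!N_k'=\sigma_k$ on $(0,\infty)$, such that locally uniformly in $E>0$,
\begin{equation}\label{eq:Lif}
N(\rho,E)\sim\sum_{k=0}^\infty N_k(E)\rho^k,\qquad\rho\to0.
\end{equation}
\item If $u$ is repulsive, there is $c_0>0$ such that $N$ is jointly $C^\infty$
on the set $E>0$, $0\leq\rho<c_0\kappa(E)$. In particular \eqref{eq:Lif} may be
differentiated any number of times.
\item Suppose in addition that $\theta\mapsto u(e^\theta x)$ extends
holomorphically to a fixed disc about $0$, with $|u(e^\theta x)|\leq Cu(x)$.
Then $N$ is real analytic on that set. For each $E_1$ there is $c>0$ such that
the series in \eqref{eq:Lif} converges to $N(\rho,E)$ when $0<E\leq E_1$ and
$\rho\leq cE$.
\end{enumerate}
\end{thm*}

Part (ii) applies, with $q=\infty$, to every nonzero $u\in C_c^\infty$ that is
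non-increasing along rays. It applies with $q=2$ to all positive multiples of
$e^{-|x|^2}$, $e^{-\langle x\rangle}$, $\langle x\rangle^{-\alpha}$ and the
standard bump function. For these it gives smoothness at every density, when
$E>C\max(\rho,\rho^2)$. Part (iii) applies to all positive multiples of
$\langle x\rangle^{-\alpha}$. We prove nothing about hard obstacles, or about
smoothness at lower energies.

In one dimension there are exact formulae, going back to \cite{FL}. For
$d\geq2$ the Poisson model is localized near the bottom of the spectrum
\cite{GHK}, but we know of no published proof that its density of states is even
continuous. Hasler and Koberstein \cite{HK} obtained weak coupling expansions for
it whose coefficients have finite limits on the real axis; the expansions
themselves keep the spectral parameter off the axis. For Anderson models,
smoothness is known at strong disorder and in the localized regime \cite{BH,DKM},
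and there are results for special single-site laws, see \cite{DFS,FH} for recent
ones. For Gaussian potentials, regularity inside the band at weak disorder was
posed as a problem in \cite{DR}, following the work \cite{Po,MPR} with an
infrared cutoff. Parts (ii) and (iii) settle the counterpart of that problem for
repulsive Poisson scatterers. They include energies at which the states are
expected to be extended when $d\geq3$.

The starting point is the mechanism of \cite{VW}. There a trace is regarded as
the pairing of a kernel with the diagonal. The symbol of the generator of
dilations vanishes on the wave front set of the diagonal, and it is strictly
monotone along the dynamics. Together these facts make the trace smooth in the
energy. We apply this to the trace per unit volume, dilating the particle and
all the scatterers at once. We use it in the form of complex scaling \cite{AC},
which is also pointed out in \cite{VW}. A dilation by $e^{it}$ makes $H$
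dissipative at a rate proportional to $t$, by a positive commutator estimate in
the tradition of \cite{La,Mo}. The diagonal is preserved, but the density becomes
$e^{idt}\rho$.

The main difficulty is that a Poisson law with complex density has total
variation exponentially large in the volume. We show that this change of law is
equivalent, by a similarity, to a \emph{bounded} perturbation of the operator.
The perturbation is $O(t)$ uniformly in the volume, with a constant that is small
at low density, so the dissipation absorbs it. Dilations of the disorder have
been used before. Duerinckx and Shirley \cite{DS} built Mourre estimates on
probability space from them, under a truncation in Wiener chaos, and Sznitman
\cite{Sz} used them to bound the concentration of a ground state energy among
Poisson obstacles.

Section~\ref{sec:not} fixes notation and reduces smoothness to approximation by
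holomorphic functions. Section~\ref{sec:complex} treats complex densities, and
Section~\ref{sec:dil} treats dilations. Parts (ii) and (iii) are proved in
Section~\ref{sec:smooth}, and part (i) in Section~\ref{sec:low}. The appendix
contains the proofs of the two commutator estimates.

\section{Notation and preliminaries}\label{sec:not}
Let $m(x)=\langle x\rangle^{-\alpha}$, and let $\X$ be the space of continuous
$v:\R^d\to\Cx$ with $\|v\|=\sup|v|/m<\infty$. Write
$v^\omega=\sum_{y\in\omega}v(\cdot-y)$. Given $L\geq1/2$ and an integer $K$, tile
$\R^d$ by translates of $Q=[0,L)^d$. The \emph{thinned} configuration
$\omega^\flat$ is obtained by emptying each cube that contains more than $K$
points. When there is no thinning we put $Q=[0,1)^d$.

For real $v\in\X$, let $N(\rho,v;E)$ and $N^\flat(\rho,v;E)$ be the right
continuous integrated densities of states of $H=-\Delta+V$, with $V=v^\omega$ and
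$V=v^{\omega^\flat}$ respectively. Each is, at its continuity points, the limit
of the mean Dirichlet counting functions per unit volume of large cubes. The
integral of $\phi$ against it is the mean of $\Ex\,\phi(H)(x,x)$ over $x\in Q$.
See \cite{PF} for these facts.

We use resolvents only in the following two cases, in which $V$ has a
deterministic lower bound.
\begin{itemize}
\item[(a)] There is no thinning and $|\im v|\leq\frac14\re v$. We put $\beta=10$.
\item[(b)] There is thinning and $\|v\|\leq\|u\|+1$. We fix $\beta\geq10$,
depending on $K$, such that $|V|\leq\beta/10$.
\end{itemize}
For real $v$, with $N^\flat$ in place of $N$ in case (b), set
\[
p(\lambda)=(\lambda+\beta)^{2d},\qquad
F(\rho,v,z)=\int\frac{dN(\rho,v;\lambda)}{(\lambda-z)p(\lambda)}.
\]
By the Feynman--Kac formula \cite{Si}, a complex potential $U$ with
$\re U\geq b>0$ satisfies
\begin{equation}\label{eq:dom}
|(-\Delta+U)^{-1}f|\leq(-\Delta+b)^{-1}|f|,
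\end{equation}
also with Dirichlet conditions on the left. The kernel of $(-\Delta+1)^{-d}$ is
square integrable, so $p(H)^{-1}(x,x)\leq C$ and $\int p^{-1}dN\leq C$.

We write $\Lambda\uparrow\R^d$ for any sequence of bounded Borel sets that
eventually contain each ball. Suppose that $\omega$ is replaced by
$\omega\cap\Lambda$ before thinning, with $H$ still acting on $\R^d$. Then in
cases (a) and (b), $\Ex\,\phi(H)(x,x)$ tends to its value for $\omega$, for each
$x$ and each continuous $\phi=O(\lambda^{-2d})$. For $\phi=e^{-s\lambda}$ this is
dominated convergence in the Feynman--Kac formula. The general case follows from
the continuity theorem for Laplace transforms, since the measures involved give
mass $O(\lambda^{d/2})$ to $(-\infty,\lambda]$, uniformly in $\Lambda$.

In the next two lemmas $0<\eta\leq1$, and the constants are uniform for bounded
$E$, $\rho$, $\|v\|$ and $\beta$.

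\begin{lemma}\label{lem:comp}
Let $V_0,V_1$ be two real potentials as above, thinned or not, built from the
same Poisson process. Let $\delta=\sup_x(\Ex|V_0(x)-V_1(x)|^2)^{1/2}$. Then
\begin{equation}\label{eq:compN}
N_{V_0}(E)\leq N_{V_1}(E+\eta)+C\delta/\eta.
\end{equation}
If both are $\geq-\beta/2$, and $\dist(z,[-\beta/2,\infty))\geq\eta$, then
\begin{equation}\label{eq:compF}
|F_{V_0}(z)-F_{V_1}(z)|\leq C\delta/\eta^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $H_s$ be the Dirichlet operator on a cube with potential
$V_s=(1-s)V_0+sV_1$. Then
$\partial_s\tr\phi(H_s)=\int(V_1-V_0)(x)\,\phi'(H_s)(x,x)\,dx$. For
\eqref{eq:compN}, let $\phi$ decrease from $1$ to $0$ on $[E,E+\eta]$, with
$|\phi'|\leq C\eta^{-1}e^{-\lambda}$. The Feynman--Kac formula and Jensen's
inequality give $\Ex[e^{-H_s}(x,x)^2]\leq C\sup_y\Ex e^{2|V_s(y)|}\leq C$. For
\eqref{eq:compF}, take $\phi=(\lambda-z)^{-1}p^{-1}$, so that
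$|\phi'|\leq C\eta^{-2}p^{-1}$. In each case apply the Cauchy--Schwarz
inequality, divide by the volume, and let the cube grow.
\end{proof}

The next lemma is a form of Pleijel's inversion formula \cite{Pl}.

\begin{lemma}\label{lem:inv}
In cases (a) and (b), let $z_1<E$ be a real point to the left of the support of
$dN$. For a path in the upper half plane,
\[
\Big|N(E)+\frac1\pi\im\int_{E+i\eta}^{z_1}p(z)F(z)\,dz\Big|
\leq C\big(\eta\im F(E+i\eta)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $\lambda>z_1$, $\lambda\neq E$, the residue theorem gives
\[
-\frac1\pi\im\int_E^{z_1}\frac{p(z)}{\lambda-z}\,dz=p(\lambda)1_{\lambda\leq E}.
\]
Since $p(E+is)=p(E)+O(s)$, the segment $[E,E+i\eta]$ contributes at most
$C\eta/|\lambda-E-i\eta|$ to the left side. The resulting estimate for the
remaining path extends to $\lambda=E$ by continuity from the left. Integrate it
against $p^{-1}dN$ and use the Cauchy--Schwarz inequality.
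\end{proof}

We return to $N(\rho,E)=N(\rho,u;E)$. Distances in the $(\rho,E)$ plane are taken
in the maximum norm.

\begin{Def}
$N$ is \emph{approximable} on a compact set $\K\subset[0,\infty)\times(0,\infty)$
if there is $b>0$ with the following property. For every $A$ and all sufficiently
small $\ep$, there is a function $N^\ep$ on the $\ep^b$-neighborhood of $\K$ in
$[0,\infty)\times\R$ such that $|N-N^\ep|\leq\ep^A$ there, and $N^\ep$ extends
holomorphically, with bound $\ep^{-b}$, to the bidisc of radius $\ep^b$ about
each point of $\K$.
\end{Def}

\begin{lemma}\label{lem:appr}
If $N$ is approximable on a rectangle, it is $C^\infty$ there, up to the
boundary. If $N$ is approximable on $\{0\}\times I$, $I$ an interval, it has an
expansion \eqref{eq:Lif} uniformly on $I$, with $N_k\in C^\infty(I)$.
\end{lemma}

\begin{proof}
Suppose that $f$ is holomorphic on the unit bidisc, $|f|\leq1$, and
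$|f|\leq\delta$ on $[0,\frac12]^2$. The two constants theorem, applied in each
variable, gives $|f|\leq\delta^\vartheta$ on the bidisc of radius $\frac12$, with
an absolute $\vartheta>0$.

Fix $k$. For large $j$ let $\ep_j=2^{-j}$, $r_j=\ep_{j+1}^b$ and
$D_j=N^{\ep_{j+1}}-N^{\ep_j}$. About each point of $\K$ we get
$|D_j|\leq C\ep_j^{\vartheta A-b}$ on the bidisc of radius $r_j/2$. If $A$ is
large, Cauchy's estimates show that the derivatives of $D_j$ of order $\leq k+1$
are $O(r_j^{k+1})$ on the bidisc of radius $r_j/4$. Hence these derivatives of
$N^{\ep_j}$ converge uniformly on $\K$, with error $O(r_j^{k+1})$. They are also
bounded, uniformly in $j$, on the bidiscs of radius $r_j/4$. The first claim
follows.

For the second, let $N_l=\lim_j\partial_\rho^lN^{\ep_j}(0,\cdot)/l!$, which lies
in $C^{k-l}(I)$. Given a small $\rho>0$, choose $j$ with
$r_{j+1}\leq4\rho<r_j$. Taylor's formula for $N^{\ep_j}$ gives
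$N=\sum_{l\leq k}N_l\rho^l+O(\rho^{k+1})$. The coefficients of such an expansion
are unique, so they do not depend on $k$, and they are smooth.
\end{proof}

\section{Complex densities}\label{sec:complex}
Assume (a) or (b), and let $|a-1|\leq1/10$. For finite $\omega$ put
$R_\omega(z)=(-a\Delta+V-z)^{-1}$. We have $\re(a^{-1}(V+\beta))\geq5$. By
\eqref{eq:dom} and the Feynman--Kac formula, the kernel of $R_\omega(-\beta)^d$
is a bounded continuous $L^2$-valued function of either variable. So, whenever
$R_\omega(z)$ exists,
\[
X_\omega=R_\omega(-\beta)^dR_\omega(z)R_\omega(-\beta)^d
\]
has a continuous kernel, bounded by $C\|R_\omega(z)\|$ and depending
holomorphically on $a$, $v$ and $z$. If $\|R_\omega(z)\|$ is bounded uniformly in
$\omega$, we define the entire function
\begin{equation}\label{eq:G}
G_{\Lambda,x}(\zeta)=e^{-\zeta|\Lambda|}\sum_{k=0}^\infty\frac{\zeta^k}{k!}
\int_{\Lambda^k}X_{\{y_1,\dots,y_k\}}(x,x)\,dy.
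\end{equation}
Let $G_\Lambda(\zeta;a,v,z)$ be its mean over $x\in Q$. For $\zeta\geq0$,
\eqref{eq:G} is an expectation over the Poisson process of density $\zeta$ in
$\Lambda$.

\begin{prop}\label{prop:complex}
Let $M\geq1$, and suppose that $\|R_\omega(z)\|\leq M$ for all finite $\omega$.
Let $\rho>0$ and $h=|\zeta-\rho|\leq2\rho$. In case (a) assume that
\begin{equation}\label{eq:ca}
Mh\big(1+(s/\rho)^{1/2}\big)\leq c,\qquad s=\min\big(1,(\re z)_++1/M\big).
\end{equation}
In case (b) assume that $\rho L^d\leq1$ and $Mh\rho^{-1/2}\leq c$. Then
$|G_{\Lambda,x}(\zeta)|\leq CM$ for all $\Lambda$ and $x$. The constants $c,C>0$
depend only on $d$, $\alpha$, a bound for $\|v\|$, and, in case (b), on $L$.
\end{prop}

\begin{proof}
Divide $\Lambda$ into finitely many cells $\Lambda_j$. In case (b) intersect it
with the thinning cubes, and put $\mu=\rho L^d$. In case (a) intersect it with
the slabs obtained by cutting each unit cube into $\lceil\rho\rceil$ equal parts,
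and put $\mu=\rho/\lceil\rho\rceil$. With $m_j(x)=\sup_{y\in\Lambda_j}m(x-y)$,
\[
\rho|\Lambda_j|\leq\mu\leq1,\qquad\mu\geq C^{-1}\min(1,\rho),\qquad
\sum_jm_j\leq C\rho/\mu.
\]
Let $\omega$ have density $\rho$ in $\Lambda$, and let $n_j$ be the number of
points of $\omega_j=\omega\cap\Lambda_j$. Then $V=\sum V_j$, where $V_j$ depends
only on $\omega_j$ and $|V_j|\leq Cn_jm_j$. Moreover,
\[
G_{\Lambda,x}(\zeta)=\Ex\Big[\prod_j(1+g_j)\,X_\omega(x,x)\Big],\qquad
g_j=e^{-(\zeta-\rho)|\Lambda_j|}(\zeta/\rho)^{n_j}-1,
\]
and $\Ex g_j=0$. Differentiating in $\zeta$ gives
$|g_j|\leq e^2(h/\rho)(\mu+n_j)3^{n_j}$. Since $n_j$ is Poisson with mean at most
$\mu\leq1$, for each $x$ we have
\begin{equation}\label{eq:mom}
\Ex|V_j|^2\leq C\mu m_j^2,\qquad
\Ex\big[|V_j|^l|g_j|^2\big]\leq C(h/\rho)^2\mu\,m_j^l,\quad l=0,1,2.
\end{equation}

\emph{The similarity.} Let $\mathfrak h$ be the $L^2$ space of the process, and
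let $\Pi_j$ be the projection which integrates out $\omega_j$. The operators
$S_j=1+g_j\Pi_j$ act on different tensor factors of $\mathfrak h$. Since
$\Ex g_j=0$, we have $S_j^{-1}=1-g_j\Pi_j$. Their product $S$ satisfies
$S1=\prod(1+g_j)$ and $S^*1=1$. Regard $P=-a\Delta+V$, $R(z)$ and $X$ as direct
integrals acting on $L^2(\R^d;\mathfrak h)$. For $f,f'\in L^2(\R^d)$,
\begin{equation}\label{eq:vac}
\Ex\Big[\prod_j(1+g_j)\langle f',X_\omega f\rangle\Big]
=\langle f'\otimes1,S^{-1}XS(f\otimes1)\rangle.
\end{equation}
Now $S_j$ commutes with $\Delta$ and with $V_i$ for $i\neq j$. Therefore
\begin{equation}\label{eq:sim}
S^{-1}PS=P+B,\quad B=B'-B'',\quad
B'=\sum_jV_jg_j\Pi_j,\quad B''=\sum_jg_j\Pi_jV_jS_j.
\end{equation}
These operators act on $\mathfrak h$ at each fixed $x$, and \eqref{eq:mom} gives
\begin{equation}\label{eq:B}
\|B''(x)\|\leq Ch,\qquad\|B'(x)\|\leq Ch\mu^{-1/2}\leq Ch(1+\rho^{-1/2}).
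\end{equation}
To justify \eqref{eq:sim}, consider the $\psi$ with
$\Ex[(1+\sum n_j)^2\|\psi\|_{H^2}^2]<\infty$. They form a core for $P$ which is
preserved by $S^{\pm1}$. The identity holds there, and extends by closure.

\emph{The resolvent bound.} We claim that $\|R(z)B\|\leq1/2$ if $c$ is small.
This follows from \eqref{eq:B} in case (b), and in case (a) if $s=1$. In the
remaining case $\sum|V_j|\leq2\re V$. Since $\Pi_j\psi$ is independent of
$\omega_j$, the Cauchy--Schwarz inequality and \eqref{eq:mom} with $l=1$ give
\[
|\langle\varphi,B'\psi\rangle|\leq Ch\rho^{-1/2}\|(\re V)^{1/2}\varphi\|\,\|\psi\|.
\]
For $\varphi=R(z)^*f$, the real part of $\langle\varphi,f\rangle$ yields
\[
\|(\re V)^{1/2}\varphi\|^2\leq\big((\re z)_+M^2+M\big)\|f\|^2=sM^2\|f\|^2.
\]
Thus $\|R(z)B'\|\leq CMh(s/\rho)^{1/2}$, and the claim follows. The operator
$\tilde R(z)=S^{-1}R(z)S$ satisfies $(1+R(z)B)\tilde R(z)=R(z)$, so
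$\|\tilde R(z)\|\leq2M$.

\emph{The diagonal.} Since $M\geq1$ and $s\geq1/M$, the hypotheses and
\eqref{eq:B} also give $\sup_x\|B(x)\|\leq1$. By Minkowski's inequality,
\eqref{eq:dom} holds for $\mathfrak h$-valued functions, with norms in place of
absolute values. Expanding $a\tilde R(-\beta)$ in powers of $a^{-1}B$, we see
that it is dominated in this sense by
$\sum_{k\geq0}2^k(-\Delta+5)^{-k-1}=(-\Delta+3)^{-1}$. Hence
$\tilde R(-\beta)^d$ maps $L^1$ to $L^2$, and $L^2$ to $L^\infty$, with norm at
most $C$. So \eqref{eq:vac} is bounded by $CM\|f\|_{L^1}\|f'\|_{L^1}$. The
averaged kernel is continuous, so it is bounded by $CM$ on the diagonal.
\end{proof}

\begin{cor}\label{cor:off}
Let $v$ be real, $a=1$ and $\rho_0\geq0$. In case (a), if
$\delta=\min(1,\dist(z,[0,\infty)))>0$, then
$|G_{\Lambda,x}(\zeta)|\leq C/\delta$ for $|\zeta-\rho_0|<c\delta^2/|z|$. In case
(b), if $\rho_0L^d\leq1$ and $\delta=\min(1,|\im z|)>0$, the same bound holds for
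$|\zeta-\rho_0|<c\delta^2$.
\end{cor}

\begin{proof}
Let $r$ be the stated radius. Apply the proposition with $M=1/\delta$ and
$\rho=\max(\rho_0,r)$. Then $h\leq2r$, and $s\leq2|z|$ in case (a).
\end{proof}

\section{Dilations}\label{sec:dil}
Write $v_\theta(x)=v(e^\theta x)$. For real $\theta$, the unitary map
$\psi\mapsto e^{d\theta/2}\psi(e^\theta\cdot)$ takes $-\Delta+v^\omega$ to
$-e^{-2\theta}\Delta+(v_\theta)^{e^{-\theta}\omega}$. It maps the diagonal to
itself and multiplies kernels by $e^{d\theta}$. The process $e^{-\theta}\omega$
has density $e^{d\theta}\rho$. Thus, for real $v$ and $\theta$, and $\rho\geq0$,
\begin{equation}\label{eq:scale}
\lim_{\Lambda\uparrow\R^d}e^{-d\theta}
G_\Lambda(e^{d\theta}\rho;e^{-2\theta},v_\theta,z)=F(\rho,v,z).
\end{equation}
In case (b) the right side refers to thinning in cubes of side $e^\theta L$.

To make $\theta$ complex we approximate $u$. Fix an integer $J\geq6$. Choose
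$f(s)$, a real polynomial times $e^{-s^2}$, with $\int f=1$ and $\int s^jf=0$ for
$0<j<2J$. For small $\ep$ and $|\theta|\leq\ep$, set
\[
u^\ep_\theta(x)=\frac1\ep\int f\Big(\frac{s-\theta}\ep\Big)u(e^sx)\,ds
+\ep^J(1+e^{2\theta}|x|^2)^{-\alpha/2}.
\]
This is holomorphic in $\theta$ with values in $\X$. For real $\theta$ it is the
dilate of the real function $u^\ep=u^\ep_0$. The kernel reproduces polynomials of
degree less than $2J$, also for complex $\theta$, and
$|\partial_s^ju(e^sx)|\leq C_je^{\alpha|s|}m(x)$. So Taylor's formula gives
\begin{equation}\label{eq:taylor}
u^\ep_\theta=\sum_{j<2J}\frac{\theta^j}{j!}(x\cdot\nabla)^j(u+\ep^Jm)
+O(\ep^{2J}m),\qquad|\theta|\leq\ep.
\end{equation}
In particular $\|u^\ep-u\|\leq2\ep^J$. By Cauchy's estimate there is $C_1$,
depending only on $u$ and $J$, such that
\begin{equation}\label{eq:C1}
\|u^\ep_\theta-u\|\leq C_1\ep,\qquad\|\im u^\ep_\theta\|\leq C_1|\im\theta|,
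\qquad|\theta|\leq\ep/2.
\end{equation}

Without thinning, arbitrarily many scatterers may overlap. The errors must then
be small relative to the potential itself.

\begin{Def}
Let $u$ be repulsive and $0<t\leq1/(100d)$. A real $v\in\X$ is
\emph{$t$-admissible} if $v_\theta$ extends holomorphically to $|\theta|<2t$,
with values in $\X$, and for some $\ut=u+\delta m$ with $0\leq\delta\leq1$,
\begin{equation}\label{eq:adm}
|v_\theta-\ut|\leq\ut/10\quad(|\theta|<2t),\qquad
\im v_{it}\leq-t\wt+t^{5/4}\ut.
\end{equation}
Here $\wt=-x\cdot\nabla\ut$.
\end{Def}

\begin{lemma}\label{lem:adm}
If $u$ is repulsive, then $u^\ep$ is $\ep^4$-admissible for small $\ep$. Under the
hypothesis of part (iii) of the Theorem, $u$ itself is $t$-admissible for small
$t$.
\end{lemma}

\begin{proof}
Let $\ut=u+\ep^Jm$. For $0\leq s\leq\ep$ we have $0\leq u(e^sx)\leq u(x)$. The
Taylor polynomial of degree $2J-1$ of this function of $s$ is therefore bounded
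on $[0,\ep]$ by $u(x)+C\ep^{2J}m(x)$. By the equivalence of norms on polynomials,
$|(x\cdot\nabla)^j\ut|\leq C\ep^{-j}\ut$ for $j<2J$. For $|\theta|<2\ep^4$,
\eqref{eq:taylor} now gives $u^\ep_\theta=\ut-\theta\wt+O(\ep^6\ut)$ and
$\theta\wt=O(\ep^3\ut)$. This implies \eqref{eq:adm}. In the analytic case,
Cauchy's estimates give $|(x\cdot\nabla)^ju|\leq C^{j+1}j!\,u$, and
\eqref{eq:adm} holds with $\ut=u$.
\end{proof}

We now state the two commutator estimates. Both are deterministic, and they are
proved in the appendix.

\begin{prop}\label{prop:rep}
Let $u$ be repulsive. There is $c_1\in(0,1)$, depending only on $u$, with the
following property. Let $E>0$, and let $v$ be $t$-admissible with
$t^{1/4}\leq c_1\kappa(E)/E$. If $\re z=E$ and $\im z\geq-c_1t\kappa(E)$, then for
all finite $\omega$,
\[
\|(-e^{-2it}\Delta+v_{it}^\omega-z)^{-1}\|\leq(c_1t\kappa(E))^{-1}.
\]
\end{prop}

\begin{prop}\label{prop:sparse}
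Let $u$ be arbitrary. Given $J$, $K$ and a compact interval
$I'\subset(0,\infty)$, there are $L\geq1$ and $c,C>0$ such that the following
holds for small $\ep$. If $|\theta|\leq\ep/2$, $\im\theta\geq0$, $\re z\in I'$ and
$\im z>-c\im\theta$, then for all finite $\omega$,
\[
\|(-e^{-2\theta}\Delta+(u^\ep_\theta)^{\omega^\flat}-z)^{-1}\|
\leq\frac C{\im\theta+(\im z)_+}.
\]
\end{prop}

\section{Smoothness of the density of states}\label{sec:smooth}
In this section $u$ is repulsive and we are in case (a). The dissipation and the
change of density are both proportional to $t$. For this reason the constant
$c_0$ below does not depend on $t$.

\begin{prop}\label{prop:cont}
There is $c_0>0$, depending only on $u$, such that for each $E_1$ there are
$c,C>0$ with the following property. Let $0<E\leq E_1$ and
$0\leq\rho_0\leq c_0\kappa(E)$, and let $v$ be $t$-admissible with $t\leq c$. Then
$N(\cdot,v;\cdot)$ extends holomorphically, with bound $Ct^{-2}$, to the bidisc of
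radius $ct^4E$ about $(\rho_0,E)$.
\end{prop}

\begin{proof}
Write $\kappa=\kappa(E)$, $M=2/(c_1t\kappa)$ and
\[
Z=\{z:\ |\re z-E|<E/2,\ \im z>-1/M\}.
\]
For $t$ small, depending on $E_1$, we have $M\geq1$. By
Proposition~\ref{prop:rep}, the resolvent of
$-e^{-2\theta}\Delta+v_\theta^\omega$ is bounded by $M$ on $Z$ when $\theta=it$.
For every $|\theta|<2t$ this operator is m-sectorial, with numerical range in
$|\im\lambda|\leq\re\lambda$. So the same bound holds for all these $\theta$ on
$Z_Y=Z\cap\{\im z>Y\}$, if $Y$ is large.

In \eqref{eq:ca} we have $s\leq\min(1,2E)\leq2\kappa$. Hence there is
$c_2\in(0,c_1)$, depending only on $u$, such that Proposition~\ref{prop:complex}
applies for $\zeta$ in the connected open set
\[
\Sigma=\bigcup_{0<\rho\leq\kappa}
\big\{\zeta:\ |\zeta-\rho|<\min\big(2\rho,\,c_2t\sqrt{\kappa\rho}\big)\big\}.
\]
Thus $|G_\Lambda(\zeta;e^{-2\theta},v_\theta,z)|\leq CM$ on
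$\Sigma\times\{|\theta|<2t\}\times Z_Y$ and on $\Sigma\times\{it\}\times Z$. By
\eqref{eq:scale}, these functions converge as $\Lambda\uparrow\R^d$ when
$\zeta\geq0$ and $\theta$ is real. Vitali's theorem gives a holomorphic limit
$G(\zeta,\theta,z)$ on the first set, and then on the second.

Put $\rho_1=c_2^2t^2\kappa/4$, $r=\rho_1/8$ and $c_0=(c_2/8d)^2$. We claim that
$e^{d\theta}\rho\in\Sigma$ for complex $\rho$ with $|\rho-\rho_0|<r$ and
$|\theta|<2t$. The disc of $\Sigma$ centered at $\rho_1$ has radius $2\rho_1$,
which settles the case $\rho_0\leq\rho_1/4$. Otherwise we use
\[
|e^{d\theta}\rho-\rho_0|<2r+4dt\rho_0.
\]
Each term on the right is at most half the radius of the disc centered at
$\rho_0$. This proves the claim.

For such $\rho\geq0$ and $z\in Z_Y$, the function
$e^{-d\theta}G(e^{d\theta}\rho,\theta,z)$ is holomorphic in $\theta$. By
\eqref{eq:scale} it equals $F(\rho,v,z)$ for real $\theta$, so it is constant.
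Therefore
\[
F(\rho,v,z)=e^{-idt}G(e^{idt}\rho,it,z),
\]
first on $Z_Y$ and then on $Z\cap\{\im z>0\}$. The right side continues $F$, with
bound $CM$, to the bidisc of radius $r$ about $(\rho_0,E)$.

Let $\eta\to0$ in Lemma~\ref{lem:inv}. At real points $(\rho,E')$ of this bidisc
with $\rho\geq0$,
\[
N(\rho,v;E')=-\frac1\pi\im\Phi(\rho,E'),\qquad
\Phi(\rho,E')=\int_{E'}^{-E}p(z)F(\rho,v,z)\,dz.
\]
Take the polygonal path through $E+ir/2$, $E+iE$ and $-E+iE$. After its first
segment, $|z|\leq2E$ and $\dist(z,[0,\infty))\geq r/2$. There
Corollary~\ref{cor:off} and Vitali's theorem continue $F$ to
$|\rho-\rho_0|<cr^2/E$, with bound $C/r$. For $E\leq E_1$ the number $r$ is
comparable to $t^2E$. So $\Phi$ is holomorphic and $O(t^{-2})$ on a bidisc of
radius $ct^4E$. The same holds for
$(\Phi(\rho,E')-\overline{\Phi(\bar\rho,\bar E')})/2i$, which extends $\im\Phi$.
\end{proof}

Let $\K$ be a compact rectangle in the set $E>0$, $0\leq\rho<c_0\kappa(E)$, and
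put $N^\ep=N(\cdot,u^\ep;\cdot)$. By Lemma~\ref{lem:adm} and the proposition,
$N^\ep$ is holomorphic and $O(\ep^{-8})$ on bidiscs of radius $c\ep^{16}$ about
the points of $\K$. Its Lipschitz constant on the bidiscs of half that radius is
$O(\ep^{-24})$. Apply \eqref{eq:compN} in both directions, with
$\delta=O(\ep^J)$ and $\eta=\ep^{J/2}$. For large $J$ this gives
\[
|N-N^\ep|\leq C\ep^{J/2-24}
\]
within distance $\ep^{17}$ of $\K$. Since $J$ is arbitrary, $N$ is approximable on
$\K$ with $b=17$, and Lemma~\ref{lem:appr} shows that it is smooth.

In the analytic case we apply the proposition to $v=u$, with a fixed $t$. This
gives analyticity. Taking $\rho_0=0$ shows that $N(\cdot,E)$ is the sum of its
Taylor series for $\rho\leq cE$. Parts (ii) and (iii) of the Theorem follow.

\begin{thm}\label{thm:smooth}
If $u$ is repulsive, then $N$ is $C^\infty$ on the set $E>0$,
$0\leq\rho<c_0\kappa(E)$. If also $u(e^\theta x)$ is holomorphic and $O(u(x))$ on
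a fixed disc about $\theta=0$, then $N$ is real analytic there. In that case its
Taylor series at $\rho=0$ converges to it for $0<E\leq E_1$ and
$\rho\leq c(E_1)E$.
\end{thm}

\section{Low density asymptotics}\label{sec:low}
Now let $u$ be arbitrary. Large clusters may trap the particle, so we remove them
by thinning. This breaks the dilation symmetry, but only by a high power of
$\rho$.

Let $I,I'\subset(0,\infty)$ be compact intervals, with $I$ in the interior of
$I'$. We show that $N$ is approximable on $\{0\}\times I$. Fix a large $K$, put
$J=K$, and take $L$ from Proposition~\ref{prop:sparse}. Constants may depend on
these choices, but not on $\ep$ or $\Lambda$. We are in case (b). Set
\[
\Psi_\Lambda(\rho,\theta,z)=e^{-d\theta}
G_\Lambda(e^{d\theta}\rho;e^{-2\theta},u^\ep_\theta,z),\qquad
\theta\in D=\{|\theta|\leq\ep/2,\ \im\theta\geq0\}.
\]
Let $\Gamma_E$ be the polygonal path with vertices $E$, $E+i$, $-\beta+i$,
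$-\beta$. Let $\Gamma'$ be the union, over $E\in I'$, of its last two segments. On
the $\frac12$-neighborhood of $\Gamma'$ the dilated resolvents are bounded by $4$
for small $\ep$. This follows from \eqref{eq:C1} and a Neumann series about the
self-adjoint operator $-\Delta+u^{\omega^\flat}$.

First take $\theta=i\ep/4$. Let $Z$ be the union of that neighborhood and the open
rectangle with $\re z$ in the interior of $I'$ and $-c\ep<\im z<2$. On $Z$ the
resolvents are bounded by $M=C/\ep$. Apply Proposition~\ref{prop:complex} with
reference density a small multiple of $\ep^2$. It gives
\begin{equation}\label{eq:Psi}
|\Psi_\Lambda(\rho,i\ep/4,z)|\leq C/\ep,\qquad|\rho|<c\ep^2,\quad z\in Z.
\end{equation}
Let $\Psi(\rho,z)$ be a locally uniform limit along a sequence
$\Lambda\uparrow\R^d$, and define
\[
N^\ep(\rho,E)=-\frac1\pi\im\int_{\Gamma_E}p(z)\Psi(\rho,z)\,dz.
\]
As in the previous section, $N^\ep$ extends holomorphically, with bound $C/\ep$,
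to $|\rho|<c\ep^2$, $\dist(E,I)<c\ep$.

We next compare $\Psi$ with the undilated trace. Fix $0\leq\rho<c\ep^2$ and
$0<\eta\leq\ep$. Let $z\in\Gamma_E\setminus[E,E+i\eta)$, with $E$ in the interior
of $I'$. For $\theta\in D$ the resolvents are bounded by $M=C/(\im\theta+\eta)$.
Use the reference density $e^{d\re\theta}\rho$. Then $h\leq C\rho\im\theta$, so
$Mh\rho^{-1/2}\leq C\ep$, and Proposition~\ref{prop:complex} gives
\[
|\Psi_\Lambda(\rho,\theta,z)|\leq C/\eta,\qquad\theta\in D.
\]
For $\rho=0$ this is immediate from \eqref{eq:G}.

For real $\theta$, \eqref{eq:scale} shows that $\Psi_\Lambda$ tends to
$F^\theta(z)$, the function $F(\rho,u^\ep,z)$ for thinning in cubes of side
$e^\theta L$. The number $n$ of points in such a cube satisfies
$\Ex[n^21_{n>K}]\leq C\rho^{K+1}$. By Minkowski's inequality,
\begin{equation}\label{eq:thin}
\sup_x\big(\Ex|(u^\ep)^{\omega^\flat}(x)-u^\omega(x)|^2\big)^{1/2}
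\leq C(\ep^J+\rho^{(K+1)/2})\leq C\ep^K,
\end{equation}
uniformly in these $\theta$. So $|F^\theta-F^0|\leq C\ep^K\eta^{-2}$, by
\eqref{eq:compF}.

The function $\log|\Psi_\Lambda-F^0|$ is subharmonic in $\theta$, and bounded
above on $D$ by $\log(C/\eta)$. The harmonic measure of the diameter of $D$, seen
from $i\ep/4$, is an absolute constant $\vartheta_0\in(0,1)$. Fatou's lemma
therefore gives
\[
|\Psi(\rho,z)-F^0(z)|\leq C\ep^{\vartheta_0K}\eta^{-2}.
\]
Choose $\eta=\ep^{\vartheta_0K/3}$, so that the right side is $C\eta$. By
\eqref{eq:Psi}, $|F^0(E+i\eta)|\leq C/\ep$, and the segment $[E,E+i\eta]$
contributes $O(\eta/\ep)$ to $N^\ep$. Lemma~\ref{lem:inv} now yields
\[
|N^\flat(\rho,u^\ep;E)-N^\ep(\rho,E)|\leq C(\eta/\ep)^{1/2}.
\]
Finally, $N^\ep$ has Lipschitz constant $O(\ep^{-2})$ in $E$. By \eqref{eq:compN}
and \eqref{eq:thin},
\[
|N-N^\ep|\leq C\big((\eta/\ep)^{1/2}+\eta/\ep^2+\ep^K/\eta\big)
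\]
within distance $\ep^3$ of $\{0\}\times I$. For large $K$ this is smaller than any
prescribed power of $\ep$. So $N$ is approximable with $b=3$, and
Lemma~\ref{lem:appr} gives \eqref{eq:Lif} with smooth coefficients.

It remains to identify them. For this we recover Klopp's distributional expansion
under our hypotheses. Let $\phi\in C_c^\infty(\R)$, and let
$H_\Lambda=-\Delta+u^{(\omega\cap\Lambda)^\flat}$. Apply the Helffer--Sj\"ostrand
formula to $p\phi$. Corollary~\ref{cor:off} and Cauchy's estimates show that
$\rho\mapsto\Ex\,\phi(H_\Lambda)(x,x)$ is bounded in every $C^l([0,L^{-d}])$,
uniformly in $\Lambda$ and $x$. It converges pointwise as $\Lambda\uparrow\R^d$,
and hence with all derivatives.

Thinning does not affect configurations with at most $K$ points. So for $k\leq K$
the $k$th derivative at $\rho=0$ is
\[
\int_{\Lambda^k}T_k(\phi;y)(x,x)\,dy=\int_{(\Lambda-x)^k}T_k(\phi;y)(0,0)\,dy.
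\]
Thus the limit \eqref{eq:sigma} exists, and
\[
\int\phi\,dN^\flat(\rho,u;\cdot)=\sum_{k\leq K}\sigma_k(\phi)\frac{\rho^k}{k!}
+O(\rho^{K+1}).
\]
The proof of \eqref{eq:compN}, applied to this $\phi$, shows that replacing
$N^\flat$ by $N$ changes the left side by $O(\rho^{(K+1)/2})$. Since $K$ is
arbitrary, comparison with \eqref{eq:Lif} gives $k!N_k'=\sigma_k$ on
$(0,\infty)$. This completes the proof of part (i).

\begin{thm}\label{thm:asymp}
Let $u$ be any real symbol of order $-\alpha<-d$. There are
$N_k\in C^\infty((0,\infty))$, with $k!N_k'=\sigma_k$, such that for every $l$,
locally uniformly in $E>0$,
\[
N(\rho,E)=\sum_{k\leq l}N_k(E)\rho^k+O(\rho^{l+1}),\qquad\rho\to0.
\]
\end{thm}

\appendix
\section{The positive commutator estimates}
In both propositions it suffices to bound the operator from below. Indeed, its
adjoint is its complex conjugate, and so obeys the same bound.

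We begin with repulsive potentials. The commutator of $-\Delta+\ut^\omega$ with
the generator of the joint dilations is $-2\Delta+\wt^\omega\geq0$. We must show
that it is strictly positive at energy $E$, however the scatterers pile up. Write
$\kappa=\kappa(E)$, $U=\ut^\omega$, $W=\wt^\omega$, and
\[
\mathcal D(\psi)=\int|\nabla\psi|^2+W|\psi|^2.
\]
Note that $E/\kappa\geq1$. The function $m$ satisfies \eqref{eq:rep} with some
$\gamma>0$, so all the $\ut=u+\delta m$ satisfy it with a common $\gamma$. Also
$\wt\geq w=-x\cdot\nabla u$.

\begin{lemma}\label{lem:geo}
For each $E>0$ and finite $\omega$ there is a Lipschitz function
$\chi:\R^d\to[0,1]$ such that, for all $\psi\in H^1$,
\[
\chi U\leq\frac E4\chi+\frac{CE}\kappa W,\qquad
\int\big(\kappa(1-\chi)+|\nabla\chi|^2\big)|\psi|^2\leq C\,\mathcal D(\psi).
\]
The constant depends only on $u$.
\end{lemma}

\begin{proof}
Let $\nu=\max(1,E)$ and $\ell=\ell_0\nu^{-1/(q+2)}$. If $q<\infty$, choose
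$\ell_0\leq r_0/3$ so that $u\geq u(0)/2>0$ on $|x|\leq3\ell_0$. If $q=\infty$,
choose $\ell_0\geq r_0$ so that $w\not\equiv0$ on $|x|<\ell_0$. In both cases
$\kappa\leq C\ell^{-2}$, and \eqref{eq:rep} gives $\ut\leq C(E/\kappa)\wt$ on
$|x|\geq\ell$.

Let $\mathcal Z$ be the set of $x$ such that the ball $B(x,\ell)$ contains more
than $E/(4u(0)+4)$ points of $\omega$. Put
$\chi=\min(1,\dist(\cdot,\mathcal Z)/\ell)$, with $\chi=1$ if $\mathcal Z$ is
empty. Where $\chi>0$, the points within distance $\ell$ contribute at most $E/4$
to $U$. The others contribute at most $C(E/\kappa)W$. This proves the first
inequality.

Choose a maximal $\ell$-separated set $\{x_i\}\subset\mathcal Z$. The balls
$B_i=B(x_i,2\ell)$ cover $\{\chi<1\}$ with bounded overlap. Since
$|\nabla\chi|\leq1/\ell$, it suffices to show that
\[
\ell^{-2}\int_{B_i}|\psi|^2\leq C\int_{B_i}|\nabla\psi|^2+W|\psi|^2.
\]
By Poincar\'e's inequality, this holds if $W\geq c\ell^{-2}$ on a subset of $B_i$
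of measure at least $c\ell^d$. Let $y_1,\dots,y_k$ be the points in
$B(x_i,\ell)$, so that $k\geq\max(1,c\nu)$. If $q=\infty$, use
$W\geq w(\cdot-y_1)$. If $q<\infty$, let $\bar y$ be the mean of the $y_j$. By
\eqref{eq:rep} and convexity, on $B_i$,
\[
W(x)\geq c\sum_j|x-y_j|^q\geq ck|x-\bar y|^q.
\]
Hence $W\geq c\nu\ell^q\geq c'\ell^{-2}$ on $B_i\setminus B(\bar y,\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rep}]
Let $\psi\in H^2$, $\|\psi\|=1$, and $f=(-e^{-2it}\Delta+v_{it}^\omega-z)\psi$. We
may assume $\|f\|\leq E/4$, since $c_1t\kappa\leq E/4$. The real part of
$\langle\psi,f\rangle$ gives $\int U|\psi|^2\leq2E$. Its imaginary part and
\eqref{eq:adm} then give
\begin{equation}\label{eq:im}
\|f\|\geq t\,\mathcal D(\psi)-2t^{5/4}E+\im z
\geq t\big(\mathcal D(\psi)-3c_1\kappa\big).
\end{equation}
By the real part of $\langle\chi\psi,f\rangle$ and Lemma~\ref{lem:geo},
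\begin{align*}
E\int\chi|\psi|^2&\leq\|f\|+\|\nabla\psi\|^2+\|\nabla\psi\|\,\|\psi\nabla\chi\|
+2\int\chi U|\psi|^2\\
&\leq\frac E4+\frac{CE}\kappa\mathcal D(\psi)+\frac E2\int\chi|\psi|^2.
\end{align*}
So $\int\chi|\psi|^2\leq\frac12+C\mathcal D(\psi)/\kappa$. Adding
$\int(1-\chi)|\psi|^2\leq C\mathcal D(\psi)/\kappa$, we find that
$\mathcal D(\psi)\geq4c_1\kappa$ for a suitable $c_1$. Now \eqref{eq:im} gives
$\|f\|\geq c_1t\kappa$.
\end{proof}

For general $u$ we show that a state of positive energy has little mass near a
sparse set of scatterers. We use Kato's theorem: $-\Delta+V$ has no positive
eigenvalue if $V$ is real, bounded and $o(1/|x|)$ \cite[Theorem~XIII.58]{RS}.

\begin{lemma}\label{lem:sparse}
Given $I'$, an integer $K'$ and $\delta>0$, there is $L\geq1$ with the following
property. Let $\omega$ be finite, with at most $K'$ points in each open ball of
radius $L$. If $E\in I'$, $\|\psi\|=1$ and
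$\|(-\Delta+u^\omega-E)\psi\|\leq1/L$, then $\int m^\omega|\psi|^2\leq\delta$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $L\to\infty$. Write
$f=(-\Delta+u^\omega-E)\psi$. At any $x$, the points at distance at least $L/2$
contribute $O(L^{-\alpha})$ to $m^\omega(x)$. So for large $L$,
\[
\sum_{y\in\omega}\int_{B(y,L)}m(\cdot-y)|\psi|^2\geq\frac\delta2,\qquad
\sum_{y\in\omega}\int_{B(y,L)}\big(|\psi|^2+L^2|f|^2\big)\leq2K'.
\]
Hence we can translate a suitable $y$ to the origin, and multiply $\psi$ by a
constant, so that
\[
\int_{B(0,L)}m|\psi|^2=1,\qquad
\int_{B(0,L)}\big(|\psi|^2+L^2|f|^2\big)\leq4K'/\delta.
\]
The potentials are uniformly bounded, so these functions are bounded in
$H^2_{\mathrm{loc}}$. Along a subsequence they converge in $L^2_{\mathrm{loc}}$ to
some $\psi_\infty\in L^2$. Since $m\to0$ at infinity,
$\int m|\psi_\infty|^2=1$. We may assume that $E$ converges, and that each of the
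at most $K'$ points in $B(0,L)$ converges or tends to infinity. Then
$\psi_\infty$ is an eigenfunction, with positive eigenvalue, for a finite sum of
translates of $u$. As $\alpha>1$, this contradicts Kato's theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Let $E_0=\min I'$, and choose $\delta$ with $(\|u\|+C_1)\delta\leq E_0/4$. Take
$L$ from Lemma~\ref{lem:sparse} with $K'=3^dK$, so that the lemma applies to
$\omega^\flat$. Put $c=E_0/4$, $\tau=\im\theta$ and $z=E+i\eta$. Let $\|\psi\|=1$,
and let $f$ be the image of $\psi$ under the operator to be inverted. The
imaginary part of $\langle\psi,f\rangle$ and \eqref{eq:C1} give
\begin{equation}\label{eq:im2}
\|f\|\geq\tau\Big(\|\nabla\psi\|^2-C_1\int m^{\omega^\flat}|\psi|^2\Big)+\eta.
\end{equation}
The function $m^{\omega^\flat}$ is uniformly bounded and $\tau\leq\ep$. So if
$\eta\geq C_2\ep$, with $C_2$ large, then $\|f\|\geq(\tau+\eta)/4$.

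Otherwise $|\eta|\leq C\ep$, and we may assume $\|f\|\leq\ep$. Then
$\|\Delta\psi\|\leq C$, and \eqref{eq:C1} gives
$\|(-\Delta+u^{\omega^\flat}-E)\psi\|\leq C\ep\leq1/L$. By the lemma,
$\int m^{\omega^\flat}|\psi|^2\leq\delta$, and hence
$\|\nabla\psi\|^2\geq E-\|u\|\delta-C\ep$. For small $\ep$, \eqref{eq:im2} gives
$\|f\|\geq\tau E_0/2+\eta\geq\tau E_0/4+\eta_+$.
\end{proof}

\end{document}
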